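\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cE{\mathcal E}\def\cN{\mathcal N}
\def\one{\mathbf 1}\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Multiplicative chaos and thick points for occupation times of the fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct the multiplicative chaos of the occupation times of the $d$-dimensional fractional Brownian motion with Hurst index $H=\frac1d$, $d\ge3$, in the whole subcritical range, and prove that it is the scaling limit of the thick points. The normalization differs from the planar Brownian one by an explicit power of the logarithm. The limit measure is carried by points of uncountable multiplicity.
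\end{abstract}

\section{Introduction}

Let $\{B_t,\ t\ge0\}$ be a $d$-dimensional fractional Brownian motion (fBm) whose Hurst index has the critical value $H=\frac1d$. For $d=2$ this is planar Brownian motion. For $d\ge3$ the Markov property is lost, but the occupation times still imitate the planar ones. Let $f$ be a bounded probability density on $\R^d$ with compact support, and for real $N\ge1$ put
\[
\eps=e^{-HN},\qquad f_N(x)=(2\pi)^{d/2}e^Nf(x/\eps),\qquad L_N(x)=\int_0^1f_N(B_t-x)\,dt .
\]
By self-similarity, $L_N(0)$ has the law of $(2\pi)^{d/2}\int_0^{e^N}f(B_t)\,dt$. The Kallianpur--Robbins law states that $L_N(0)/N$ converges in law to a standard exponential variable. It was proved in \cite{KR} for $d=2$ and by K\^ono \cite{Ko} for every $d$. Kasahara and Kosugi \cite{KK} found the process version, and Xu \cite{Xu} obtained the second order laws, in which $\int f=0$. See \cite{HLX,JNNP} for later work on such functionals. In the critical laws of \cite{Ko,KK,Xu} the limit is the planar Brownian one up to a constant. This raises the question of how much of the planar theory survives, and where the memory of fBm first shows.

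For $d=2$ the theory extends to the \emph{thick points}, where $L_N(x)$ is of order $N^2$. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved, for discs, that $\sup_xL_N(x)/N^2\to1$, and found the dimension of the points of thickness $a\in(0,1)$. Bass, Burdzy and Khoshnevisan \cite{BBK} built measures on such points for small $a$. A\"id\'ekon, Hu and Shi \cite{AHS} and Jego \cite{J1} reached all $a<1$. Jego also showed that these measures, called Brownian multiplicative chaos, are the scaling limits of thick points, for local times of circles \cite{J1} and for simple random walk \cite{J2}. These works rely on the Markov property and on excursion theory. We know of no such result for fBm with $d\ge3$.

In this paper we prove it. From now on $d\ge3$. Let
\[
\rho(u)=\frac{(1+u)^{2H}-1-u^{2H}}{2u^H}
\]
be the correlation of two adjacent increments of fBm of lengths $1$ and $u$, and define
\begin{equation}\label{kappa}
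\omega(u)=\big(1-\rho(u)^2\big)^{-d/2},\qquad \kappa=2\int_0^1\big(\omega(u)-1\big)\frac{du}{u}.
\end{equation}
Since $0<|\rho(u)|\le Cu^H$ and $|\rho|<1$ on $(0,1]$, we have $0<\kappa<\infty$. We also set
\[
\cE_f=-d\iint f(y)f(y')\log|y-y'|\,dy\,dy'.
\]
For random finite measures, $\nu_N\Rightarrow\nu$ means that $\E|\nu_N(g)-\nu(g)|\to0$ for every bounded continuous $g$. Our main results are the following two theorems.

\begin{theorem}\label{T1}
Let $0<a<1$. There is a random finite measure $\cM_a$ on $\R^d$, which is a function of $B$ and does not depend on $f$, such that as $N\to\infty$,
\[
N^{\frac12-a\kappa}e^{-aN}\Big(e^{2\sqrt{aL_N(x)}}-1\Big)\,dx\ \Rightarrow\ 2\sqrt{\pi a}\;e^{a\cE_f}\,\cM_a .
\]
Its total mass has finite moments of every order $p<\min(2,\frac1a)$. Almost surely, the support of $\cM_a$ is $B([0,1])$, and $\{t\in[0,1]:B_t=x\}$ is uncountable for $\cM_a$-almost every $x$.
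\end{theorem}

\begin{theorem}\label{T2}
Let $0<a<1$ and $b\in\R$. As $N\to\infty$,
\[
N^{1-a\kappa}e^{aN}\,\one_{\{L_N(x)\ge aN^2+bN\}}\,dx\ \Rightarrow\ e^{a\cE_f-b}\,\cM_a .
\]
Moreover, for every $a>0$ there is $C_{a,d}\in(0,\infty)$ such that
\begin{equation}\label{tail}
\int_{\R^d}\P\big(L_N(x)\ge aN^2+bN\big)\,dx\sim C_{a,d}\,e^{a\cE_f-b}\,N^{a\kappa-1}e^{-aN}.
\end{equation}
\end{theorem}

\begin{remark}
For $d=2$ the formula (\ref{kappa}) gives $\kappa=0$, and the normalizations become those of \cite{J1}. They are also the ones suggested by the Kallianpur--Robbins law: a small ball is visited with probability of order $1/N$, and then collects an exponential amount with mean $N$. For $d\ge3$ this prediction is too small by the unbounded factor $N^{a\kappa}$.
\end{remark}

\begin{remark}
For $a>1$ and Riemann integrable $f$ there are no thick points, with probability tending to one. Indeed, one such point would force a ball of volume $ce^{-N}$ to consist of $a'$-thick points for a slightly larger kernel, with $a'>1$. This is unlikely by (\ref{tail}) and Markov's inequality. We do not treat the convergence of the measures at $a=1$.
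\end{remark}

\begin{remark}
Points of every finite multiplicity were known to exist; see \cite{Ta} and the references therein. Theorem \ref{T1} extends to critical fBm the theorem of Dvoretzky, Erd\H os and Kakutani \cite{DEK} on points of uncountable multiplicity.
\end{remark}

The method of moments in \cite{Ko,KK,Xu} uses moments of fixed order, and there the correlations between increments disappear in the limit. Thick points are governed by moments of order about $aN$, where the correlations matter. We write the sum of all the moments as a Feynman--Kac functional of a birth process, which adds return times one by one from large scales to small. The $k$-th return time interacts with its parent and contributes a factor close to $1+a\kappa/k$. The product of these factors is of order $N^{a\kappa}$. A decomposition of fBm into layers with finite range of dependence then reduces the convergence of the measures to estimates at a single point $x$, and Theorem \ref{T2} follows from a local limit theorem.

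Several tools are borrowed. White noise on intervals goes back to Takenaka \cite{Tak} and resembles the cones of Barral and Mandelbrot \cite{BM}. The von Bahr--Esseen inequality is used as for branching random walks \cite{Bi}. The birth process replaces the Poisson process of excursions from a thick point in \cite{BBK,AHS}. The Bessel function $I_1$ also occurs in the loop soup chaos \cite{ABJL}. The Fourier approach to local limit theorems is that of Stone \cite{St}.

Section 2 collects the Gaussian estimates. Theorem \ref{T1} is proved in Section 3 and Theorem \ref{T2} in Section 4. The letters $c,C$ stand for positive constants that may vary from one occurrence to the next. They may depend on $d,f,a$ and on fixed auxiliary parameters, but never on $N$, $j$, $x$ or a finite set $K$. Variances always refer to one coordinate.

\section{Preliminaries}

Identify the open interval $(z,z+r)$ with the point $(z,r)\in\R\times(0,1]$. Let $W$ be an $\R^d$-valued white noise on this space with intensity $dz\,\sigma(dr)$, where
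\[
\sigma(dr)=H(1-2H)r^{2H-2}\,dr+H\delta_1(dr),\qquad\text{so that}\quad\sigma([r,1])=Hr^{2H-1}.
\]
The process $Z_t=W(\{I:t\in I\})$ is stationary, with covariance $\int(r-|t|)_+\sigma(dr)=\frac12(1-|t|^{2H})_+$. On intervals of length one its increments are those of fBm. We may therefore take $B_t=Z_t-Z_0$ for $t\in[0,1]$, and then
\[
L_N(x)=\ell_N(x+Z_0),\qquad\text{where}\quad\ell_N(x)=\int_0^1f_N(Z_t-x)\,dt .
\]
Convergence in the sense of $\Rightarrow$ is equivalent to weak convergence in probability together with uniform integrability of the total masses. It is thus preserved under translation by the random vector $Z_0$, and it suffices to prove the theorems for $\ell_N$.

For real $j\ge0$ write $Z=X^j+Y^j$, where $Y^j$ comes from the intervals of length at most $e^{-j}$. Let $\cF_j$ be generated by the noise on the longer intervals. Then $\cF_0$ is trivial, $X^j$ is $\cF_j$-measurable, and $Y^j$ is independent of $\cF_j$. The restrictions of $Y^j$ to sets at distance at least $e^{-j}$ are independent. Directly from the definition,
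\begin{equation}\label{var}
\begin{gathered}
\Var Y^j_t\asymp e^{-2Hj},\qquad\Var(Y^j_t-Y^j_{t'})\le|t-t'|^{2H},\\
\Var(X^j_t-X^j_{t'})\le e^{(1-2H)j}|t-t'|.
\end{gathered}
\end{equation}

\begin{lemma}\label{reg}
Let $r=e^{-j}$ and $z\ge1$. With probability at least $1-Ce^{j-cz^2}$, for all $t,t'\in[0,1]$ with $|t-t'|\le r$,
\[
|Y^j_t|\le zr^H,\qquad|X^j_t-X^j_{t'}|\le zr^H\big(|t-t'|/r\big)^{2/5}.
\]
\end{lemma}
\begin{proof}
Use $O(e^j)$ overlapping intervals of length $2r$, and rescale time by $r$ and space by $r^H$. By (\ref{var}) and Kolmogorov's criterion, the supremum and the H\"older seminorm on each interval have bounded means. Apply Gaussian concentration and a union bound.
\end{proof}

Fix $j$. For a finite set $K\subset\R$, let $v(t'|K)$ be the conditional variance of $Y^j_{t'}$ given $Y^j|_K$. The next lemma is a sharp form of local nondeterminism.

\begin{lemma}\label{lnd}
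Let $t$ be a point of $K$ nearest to $t'\notin K$. Put $u=|t'-t|$ and $v=v(t'|K)$, and let $D\le e^{-j}$.
\begin{itemize}
\item[(i)] $c\,(u\wedge e^{-j})^{2H}\le v\le u^{2H}$.
\item[(ii)] If $\dist(t,K\setminus\{t\})\ge D$, then $v\ge u^{2H}\big(1-C(u/D)^H\big)$.
\item[(iii)] If $t''\in K$, $u''=|t''-t|\ge u$ and $\dist(t,K\setminus\{t,t''\})\ge D$, then, for a two-sided fBm $B$,
\[
\big|v-\Var(B_{t'}-B_t\mid B_{t''}-B_t)\big|\le Cu^{2H}(u''/D)^H .
\]
\end{itemize}
\end{lemma}
\begin{proof}
The intervals that contain $t'$ and have length at most $u\wedge e^{-j}$ miss $K$. This gives the lower bound in (i), and (\ref{var}) gives the upper bound.

In (iii) we may assume $u''\le D/4$. Every linear combination of values of $Y^j$ has at most the variance of the same combination for $Z$. Hence $v\le\Var(B_{t'}-B_t\mid B_{t''}-B_t)$. For the other direction, let $Y'$ be the part of $Z$ coming from lengths at most $D/2$. Such an interval which contains one of $t,t',t''$ contains no point of $K\setminus\{t,t''\}$. Conditioning on all the other noise, we get $v\ge\Var(Y'_{t'}\mid Y'_t,Y'_{t''})$. Consider
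\[
\Delta_0=\frac{Y'_t}{(\Var Y'_t)^{1/2}},\qquad\Delta_1=\frac{Y'_{t'}-Y'_t}{u^H},\qquad\Delta_2=\frac{Y'_{t''}-Y'_t}{(u'')^H}.
\]
By stationarity and (\ref{var}), the covariances of $\Delta_0$ with $\Delta_1$ and $\Delta_2$ are $O((u''/D)^H)$. The covariance matrix of $(\Delta_1,\Delta_2)$ differs from the one for $B$ by $O((u''/D)^{1-2H})$, and $1-2H\ge H$. The conditional variance of $\Delta_1$ is a Lipschitz function of these entries when the covariance matrix of $(\Delta_0,\Delta_2)$ is near the identity. This proves (iii). The same argument without $\Delta_2$ proves (ii).
\end{proof}

Since $f$ is a bounded probability density, for all $z\in\R^d$,
\begin{equation}\label{one}
\E\big[f_N(Y^j_{t'}-z)\,\big|\,Y^j|_K\big]\le\min\big(v(t'|K)^{-d/2},\,Ce^N\big).
\end{equation}
We shall use constantly that $(u^{2H})^{d/2}=u$.

Let $\Sigma_K$ be the covariance matrix of one coordinate of $Y^j|_K$. For $\varphi:K\to\R^d$ put $\|\varphi\|_K^2=\sum_{t,t'}(\Sigma_K^{-1})_{tt'}\,\varphi(t)\cdot\varphi(t')$. Let $\gap K$ be the least distance between two points of $K$, and $\infty$ for a singleton.

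\begin{lemma}\label{norm}
We have
\begin{equation}\label{crude}
\|\varphi\|_K\le C|K|\,\big(\gap K\wedge e^{-j}\big)^{-H}\max_K|\varphi| .
\end{equation}
Let $t,t',u,v$ be as in Lemma \ref{lnd}, with $u\le e^{-j}$. Then $\det\Sigma_{K\cup\{t'\}}=v\det\Sigma_K$ and $\|\varphi\|^2_{K\cup\{t'\}}=\|\varphi\|_K^2+|\zeta|^2$, where the innovation $\zeta=\zeta(\varphi)$ is linear in $\varphi$ and satisfies
\begin{equation}\label{innov}
|\zeta-\Delta|\le C\big(1-vu^{-2H}\big)^{1/2}\big(\|\varphi\|_K+|\Delta|\big),\qquad\Delta=\frac{\varphi(t')-\varphi(t)}{u^H}.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from the triangle inequality and $(\Sigma_K^{-1})_{tt}=1/v(t|K\setminus\{t\})$. The identities are those of Gaussian conditioning, with
\[
\sqrt v\,\zeta=\varphi(t')-\varphi(t)-\E\big[Y^j_{t'}-Y^j_t\,\big|\,Y^j|_K=\varphi\big].
\]
The projection of $Y^j_{t'}-Y^j_t$ on the span of $Y^j|_K$ has variance at most $u^{2H}-v$. So the conditional mean is at most $(u^{2H}-v)^{1/2}\|\varphi\|_K$ in norm. Now use Lemma \ref{lnd}(i).
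\end{proof}

Finally, we shall work with the entire function
\begin{equation}\label{Phi}
\Phi(z)=\sum_{k\ge1}\frac{z^k}{k!\,(k-1)!}=\sqrt z\,I_1(2\sqrt z)\sim\frac{z^{1/4}}{2\sqrt\pi}\,e^{2\sqrt z}.
\end{equation}
The classical asymptotic relation holds as $|z|\to\infty$, uniformly in $|\arg z|\le1$. On $[0,\infty)$ the function $\Phi$ is increasing and convex, and $\Phi(az)^p\le C\Phi(a'z)$ whenever $p\ge1$ and $a'>p^2a$.

\section{Proof of Theorem \ref{T1}}

Until Proposition \ref{mart}, $a>0$ is arbitrary. Put
\[
c_N=e^{aN}N^{a\kappa},\qquad m_N(x)=\frac{\Phi(a\ell_N(x))}{c_N},\qquad m_{N,j}(x)=\E[m_N(x)\mid\cF_j].
\]
We shall first prove that $m_N(x)\,dx$ converges.

Fix an integer $j\in[0,N]$ and a point $x$, and put $h=x-X^j$. Let $dK$ be Lebesgue measure on nonempty finite subsets of $\R$, listed in increasing order. Attach to the points $t\in K$ independent marks $y_t$ with density $f$, and let $\mathbf E_y$ denote expectation over the marks. Expanding $\Phi$ gives
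\begin{equation}\label{expand}
\E\big[\Phi(ae^{i\theta}\ell_N(x))\mid\cF_j\big]=\int e^{i\theta|K|}\,\nu(dK),
\end{equation}
where
\[
\nu(dK)=\one_{\{K\subset[0,1]\}}\mathbf E_y\big[e^{-\frac12\|h+\eps y\|_K^2}\big]\lambda(dK),\qquad
\lambda(dK)=\frac{a^{|K|}}{(|K|-1)!}\,\frac{dK}{(\det\Sigma_K)^{d/2}}.
\]

We give the finite sets a genealogy. Almost every set with at least two points has a unique smallest gap. Removing the right endpoint of that gap gives its predecessor. Conversely, the sets with predecessor $K$ are the sets $K\cup\{t+u\}$ with
\[
t\in K,\qquad0<u<\gap K,\qquad(t,t+2u]\cap K=\emptyset .
\]
This correspondence has Jacobian one. The new point has distance $u$ from $K$, and adding it multiplies the density of $\lambda$ by $\frac a{|K|}v(t+u|K)^{-d/2}$.

This suggests the following birth process $(K_s)_{s\ge0}$. It starts from a set $K_0$ with $\gap K_0>e^{-j}$. At time $s$, with $u=e^{-j-s}$ and current state $K$, each $t\in K$ gives birth to the point $t+u$ at rate
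\[
\frac a{|K|}\,w_t(s),\qquad w_t(s)=u\;v(t+u|K)^{-d/2}\,\one_{\{(t,t+2u]\cap K=\emptyset\}}.
\]
By Lemma \ref{lnd}(i), $w_t\le C$, and $w_t\ge1$ whenever $w_t\ne0$. Write $n(s)=|K_s|$, $n_0=n(0)$ and $K_\infty=\bigcup_sK_s$, and let $s_1<s_2<\cdots$ be the birth times. The total birth rate is $a+V(s)\le C$, where
\[
V(s)=\frac{aR(s)}{n(s)},\qquad R(s)=\sum_{t\in K_s}\big(w_t(s)-1\big).
\]
A history on $[0,\tau]$ has density equal to the product of the rates of its births times $\exp(-\int_0^\tau(a+V))$. Since $|du|=u\,ds$, we obtain for $G\ge0$ the Feynman--Kac formula
\begin{equation}\label{FK}
\int_{\gap K>e^{-j-\tau}}G(K)\,\lambda(dK)=\int_{\gap K_0>e^{-j}}\mathbf E_{K_0}\Big[e^{a\tau+\int_0^\tau V}G(K_\tau)\Big]\lambda(dK_0).
\end{equation}
The next proposition is the source of the exponent $\kappa$.

\begin{proposition}\label{birth}
The birth process has the following properties.
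\begin{itemize}
\item[(i)] $\mathbf E_{K_0}\big[\sup_{\tau\ge0}(1+\tau)^{-a\kappa}e^{\int_0^\tau V}\big]\le Cn_0^C$, where $C$ depends only on $a$ and $d$.
\item[(ii)] Almost surely, $n(\tau)/\tau\to a$ and $\tau^{-a\kappa}e^{\int_0^\tau V}$ converges to a limit $\Lambda\in(0,\infty)$.
\item[(iii)] Let $T=\tau^{1/10}$. With probability tending to one as $\tau\to\infty$, there are at most $CT$ births in $(\tau-2T,\tau]$, they have distinct parents in $K_{\tau-2T}$, and
\[
\int_{\tau-T}^\tau|V|+\tau^{-1/2}\int_0^\tau|V|\le\tau^{-1/3}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We proceed in four steps.

\medskip\noindent\textbf{Step 1}\quad We begin with pathwise bounds. For $t\in K_s$ let $D_t=e^{-j}\wedge\dist(t,K_s\setminus\{t\})$. Then
\begin{equation}\label{w}
|w_t(s)-1|\le C(e^{-j-s}/D_t)^H .
\end{equation}
This is Lemma \ref{lnd}(ii) if $w_t\ne0$, and it holds if $w_t=0$ because then $D_t\le2e^{-j-s}$. The initial gaps exceed $e^{-j}$. The $l$-th birth creates at most two new gaps, each of length at least $e^{-j-s_l}$. Each gap borders two points. Summing (\ref{w}) therefore gives
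\begin{equation}\label{R}
|R(s)|\le Cn_0e^{-Hs}+C\sum_{s_l\le s}e^{-H(s-s_l)}.
\end{equation}
Since $n(s)\ge n_0+l$ for $s\ge s_l$, it follows that
\begin{equation}\label{RV}
\int_0^\tau|R|\le Cn(\tau),\qquad\int_0^\tau|V|\le C+C\log n(\tau).
\end{equation}

\medskip\noindent\textbf{Step 2}\quad Let $\tau\ge n_0^2$ be large and $T=\tau^{1/10}$. Call a birth at time $s$ a \emph{collision} if its parent took part, as parent or as child, in another birth during $(s-2T,s)$. For every $m$, the following hold with probability at least $1-C_m\tau^{-m}$:
\begin{itemize}
\item[(a)] each subinterval of $[0,\tau]$ of length $2T$ contains at most $CT$ births;
\item[(b)] $|n(s)-as|\le C\tau^{2/3}$ for all $s\le\tau$;
\item[(c)] there are at most $C\tau^{1/4}T$ collisions in $[\tau^{3/4},\tau]$.
\end{itemize}
For (a), the births are dominated by a Poisson process of rate $C$. For (b), $n(s)-n_0$ is a unit Poisson process run with the clock $as+\int_0^sV$, and the integral is $O(\log\tau)$ by (a) and (\ref{RV}). For (c), as long as (a) and (b) have not been violated, collisions after time $\tau^{3/4}$ occur at rate at most $CT/n(s)\le CT\tau^{-3/4}$. So they too are dominated by a Poisson process.

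The last bound also shows that a collision in $(\tau-2T,\tau]$ has probability $o(1)$. On (a), the bound (\ref{R}) gives $|R|\le CT$ on $[\tau^{3/4},\tau]$. Together with (b) and (\ref{RV}), these facts prove (iii).

\medskip\noindent\textbf{Step 3}\quad We show that (a)--(c) imply
\begin{equation}\label{intR}
\int_0^\tau R=a\kappa\tau+O(\tau^{3/4}).
\end{equation}
Consider first fBm observed at the pair $\{0,1\}$, and let $u=e^{-s}<1$. We have
\[
u\Var(B_{1+u}|B_1)^{-d/2}=\omega(u),\qquad u\Var(B_u|B_1)^{-d/2}=\frac{\omega(u/(1-u))}{1-u}.
\]
Accordingly, define
\[
\psi(s)=\big(\omega(u)-1\big)+\Big(\one_{\{u<1/2\}}\frac{\omega(u/(1-u))}{1-u}-1\Big).
\]
Then $|\psi(s)|\le Ce^{-Hs}$. The substitution $u'=u/(1-u)$ shows that the integral of the second bracket against $du/u$ over $(0,1)$ is
\[
\int_0^1\big(\omega(u')-1\big)\frac{du'}{u'}+\int_0^{1/2}\frac{du}{1-u}-\log2=\frac\kappa2 .
\]
Hence $\int_0^\infty\psi=\kappa$.

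Now let $s\in[\tau^{3/4}+2T,\tau]$, and suppose there is no collision in $(s-2T,s]$. Put $D=e^{-j-s+2T}$. The births in this window have distinct parents in $K_{s-2T}$, a set with gaps at least $D$. A child lies in the left half of the gap that follows its parent. So $K_s$ consists of singletons and parent--child pairs, at mutual distances at least $D/2$.

A pair created at a time $s_l\in(s-T,s]$ has diameter at most $De^{-T}$. By Lemma \ref{lnd}(iii) and scaling, its two points contribute $\psi(s-s_l)+O(e^{-HT})$ to $R(s)$. By (\ref{w}), every other point contributes $O(e^{-HT})$. Therefore
\[
R(s)=\sum_{s_l\le s}\psi(s-s_l)+O(\tau e^{-HT}).
\]
By (c), the remaining $s\in[\tau^{3/4},\tau]$ form a set of measure $O(\tau^{1/4}T^2)$. On this set both $R(s)$ and the sum are $O(T)$. Their integrals over $[0,\tau^{3/4}]$ are $O(\tau^{3/4})$, by (b) and (\ref{RV}). Finally, by (a) and (b),
\[
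\int_0^\tau\sum_{s_l\le s}\psi(s-s_l)\,ds=\kappa\big(n(\tau)-n_0\big)+O(T)=a\kappa\tau+O(\tau^{2/3}).
\]
This proves (\ref{intR}).

\medskip\noindent\textbf{Step 4}\quad Let $\tau^*$ be the least integer, not smaller than $n_0^2$ or than a large constant, such that (a)--(c) hold for all integers $\tau\ge\tau^*$. Its $m$-th moment is at most $C_mn_0^{2m}$. For all real $\tau\ge\tau^*$ we have (\ref{intR}), $\int_0^\tau|R|\le C\tau$, and $|a/n(\tau)-1/\tau|\le C\tau^{-4/3}$. Integration by parts shows that $\int_{\tau^*}^\infty|V(s)-R(s)/s|\,ds\le C$. It also shows that
\[
\int_{\tau^*}^\tau\frac{R(s)}s\,ds-a\kappa\log\frac\tau{\tau^*}
\]
is bounded by $C$ and converges as $\tau\to\infty$. This gives (ii). Since $\int_0^{\tau^*}|V|\le C\log\tau^*$ by (\ref{RV}), the supremum in (i) is at most $C(\tau^*)^C$, which gives (i).
\end{proof}

The very small gaps are controlled by a simpler estimate.

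\begin{lemma}\label{small}
Let $u_0\le e^{-j}$, and let $k(K)$ be the number of predecessor steps from $K$ to the first set with gap greater than $u_0$. For $z\ge1$,
\[
\int z^{k(K)}\nu(dK)\le\exp\Big(Cz\int_0^{u_0}\min(u^{-1},e^N)\,du\Big)\,\nu(\gap K>u_0).
\]
\end{lemma}
\begin{proof}
Add a point at distance $u$, integrate out its mark, and sum over the parents. By (\ref{one}) and Lemma \ref{lnd}(i), this multiplies the weight by at most $C\min(u^{-1},e^N)\,du$. The successive values of $u$ decrease, so $k$ additions come with a factor $1/k!$.
\end{proof}

\begin{proposition}\label{upper}
Let $p\ge1$ and $\eta>0$. For all integers $0\le j\le N$,
\[
\E\,m_{N,j}(x)^p\le Ce^{(ap(p-1)+\eta)j-c|x|^2},\qquad\E\,m_N(x)^p\le Ce^{(ap(p-1)+\eta)N-c|x|^2}.
\]
\end{proposition}
\begin{proof}
By Lemma \ref{small}, the total mass of $\nu$ is at most $C\nu(\gap K>e^{-N})$. Apply (\ref{FK}) with $\tau=N-j$ and Proposition \ref{birth}(i), and use $\|h+\eps y\|_{K_\tau}\ge\|h+\eps y\|_{K_0}$. This gives
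\[
m_{N,j}(x)\le Ce^{-aj}\int_{\gap K_0>e^{-j}}|K_0|^C\,\nu(dK_0).
\]
The values of $Y^j$ at the points of such a set $K_0$ are independent, so the density of $\nu$ factorizes. Put $\bar\ell=\E[\ell_N(x)|\cF_j]$. For any $a'>a$ we obtain
\begin{equation}\label{cond}
m_{N,j}(x)\le Ce^{-aj}\sum_{k\ge1}\frac{k^C(a\bar\ell)^k}{k!\,(k-1)!}\le Ce^{-aj}\Phi(a'\bar\ell).
\end{equation}
When $j=0$, only singletons $K_0$ occur, and we get
\begin{equation}\label{first}
\E\,\Phi(a\ell_N(x))\le Ce^{aN}N^{a\kappa}\,\E\ell_N(x).
\end{equation}
The proof of (\ref{first}) applies to every bounded probability density $f$, with $C$ depending only on $a,d,\|f\|_\infty$. For our $f$ we have $\E\ell_N(x)\le Ce^{-c|x|^2}$. This settles $j=0$. It also gives the second claim, because $\Phi(az)^p\le C\Phi(a''z)$ for $a''>p^2a$.

Let $j\ge1$. Let $\gamma$ be the density of $Y^j_t$, and let $\gamma'$ be the centered Gaussian density with $\delta$ times the variance, for a small $\delta>0$. Then $\gamma\le(1+\delta)^{d/2}\gamma*\gamma'$. Hence $\bar\ell\le(1+\delta)^{d/2}\E[\ell'|\cF_j]$, where
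\[
\ell'=\int_0^1(f_N*\gamma')(Z_t-x)\,dt .
\]
The kernel $f_N*\gamma'$ has the form $f'_j$ for a probability density $f'$ bounded by $C_\delta$, and $\E\ell'\le Ce^{-c|x|^2}$. By (\ref{cond}), Jensen's inequality and (\ref{first}) for $f'$,
\[
\E\,m_{N,j}(x)^p\le Ce^{-apj}\,\E\,\Phi(a''\ell')\le Ce^{(a''-ap)j}j^{a''\kappa}e^{-c|x|^2}.
\]
Here $a''$ can be taken arbitrarily close to $p^2a$.
\end{proof}

We now find the exact asymptotics. The parameter $\theta$ is needed only in Section 4.

\begin{proposition}\label{limit}
For each fixed $j$ there is an $\cF_j$-measurable function $\mu_j(x)\ge0$, not depending on $f$, such that for every $\theta\in\R$,
\[
c_N^{-1}e^{-i\theta a\sqrt N}\,\E\big[\Phi(ae^{i\theta/\sqrt N}\ell_N(x))\mid\cF_j\big]\longrightarrow a\,e^{a\cE_f-a\theta^2/2}\mu_j(x),
\]
pointwise and in $L^1(dx\otimes\P)$. Moreover $0<\int\mu_0(x)\,dx<\infty$.
\end{proposition}

\begin{proof}
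By Proposition \ref{upper} it suffices to prove pointwise convergence, so we fix $h$. Let $A>0$. By Lemma \ref{small} and (\ref{cond}), the sets with gap at most $e^{-N-A}$ have $\nu$-mass $O(e^{-A}c_N)$, uniformly in $N$. Put $\tau=N+A-j$. By (\ref{expand}) and (\ref{FK}), the other sets contribute $(1+o(1))e^{a(A-j)}$ times the integral of
\begin{equation}\label{main}
\mathbf E_{K_0}\Big[\tau^{-a\kappa}e^{\int_0^\tau V}\,\one_{\{K_\tau\subset[0,1]\}}\,e^{i\theta(n(\tau)-aN)/\sqrt N}\;\mathbf E_ye^{-\frac12\|h+\eps y\|^2_{K_\tau}}\Big]
\end{equation}
against $\lambda(dK_0)$, over the sets $K_0\subset[0,1]$ with $\gap K_0>e^{-j}$. These sets have finite $\lambda$-mass and bounded cardinality. Proposition \ref{birth}(i) thus permits dominated convergence throughout. Let $T=\tau^{1/10}$ and $\|h\|_{K_\infty}=\lim_s\|h\|_{K_s}\in[0,\infty]$.

\medskip\noindent\textbf{Step 1}\quad We treat the marks, on the event of Proposition \ref{birth}(iii) and with $n(\tau)\le C\tau$. By (\ref{crude}),
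\[
\|\eps y\|_{K_{\tau-T}}\le C\tau e^{H(A-T)}\to0,\qquad\|\eps y\|_{K_\tau}\le C\tau e^{HA}.
\]
Consider a birth at time $s_l\in(\tau-T,\tau]$, and let $y_l$ and $y_l'$ be the marks of the child and of the parent. The parent is at distance at least $\frac12e^{-j-\tau+2T}$ from the other points. By Lemma \ref{lnd}(ii) and (\ref{innov}), the innovation of $\eps y$ at this birth is $\Delta_l+O(\tau e^{HA-HT/2})$, where
\[
\Delta_l=e^{H(s_l+j-N)}(y_l-y_l').
\]
The sum $\sum_l|\Delta_l|^2$ over these births has bounded mean. If $\|h\|_{K_\infty}<\infty$, the sum of the squared innovations of $h$ after time $\tau-T$ tends to zero. In that case
\[
\|h+\eps y\|^2_{K_\tau}-\|h\|^2_{K_\infty}-\sum_l|\Delta_l|^2\to0\qquad\text{in probability}.
\]
If $\|h\|_{K_\infty}=\infty$, then $\|h+\eps y\|_{K_\tau}\ge\|h\|_{K_{\tau-T}}-o(1)\to\infty$. The parents are distinct and belong to $K_{\tau-2T}$, so the pairs $(y_l,y_l')$ are independent. In both cases we may therefore replace the last factor in (\ref{main}) by
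\[
e^{-\frac12\|h\|^2_{K_\infty}}\prod_{\tau-T<s_l\le\tau}\chi(s_l+j-N),\qquad\chi(s)=\iint f(y)f(y')e^{-\frac12e^{2Hs}|y-y'|^2}dy\,dy' .
\]
Note that $1-\chi(s)\le Ce^{2Hs}$ and $\chi(s)\le Ce^{-s}$.

\medskip\noindent\textbf{Step 2}\quad Let $\phi(s)=e^{i\theta/\sqrt N}$ for $s\le\tau-T$, and $\phi(s)=e^{i\theta/\sqrt N}\chi(s+j-N)$ for $\tau-T<s\le\tau$. The process
\[
\Pi_s=\prod_{s_l\le s}\phi(s_l)\,\exp\Big(\int_0^s(1-\phi)(a+V)\Big),\qquad s\le\tau,
\]
is the exponential martingale of the births. It is bounded uniformly in $N$, because $|\phi|\le1$, the total rate is bounded, and $\int_0^\tau(1-\operatorname{Re}\phi)$ is bounded. For fixed $s$, $\Pi_s\to1$ as $N\to\infty$. Hence $\mathbf E[U\Pi_\tau]\to\mathbf EU$ for every bounded function $U$ of a finite initial piece of the history. By approximation this extends to every integrable $U$.

By Proposition \ref{birth}(iii), $\int_0^\tau(1-\phi)V\to0$ in probability. Also,
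\[
a\int_0^\tau(\phi-1)=i\theta a\sqrt N-\frac{a\theta^2}2-a\int_{-\infty}^A(1-\chi)+o(1).
\]
We take
\[
U=\Lambda\,\one_{\{K_\infty\subset[0,1]\}}\,e^{-\frac12\|h\|^2_{K_\infty}}
\]
and conclude that (\ref{main}) tends to $\exp\big(-\frac{a\theta^2}2-a\int_{-\infty}^A(1-\chi)\big)\mathbf E_{K_0}U$.

\medskip\noindent\textbf{Step 3}\quad As $A\to\infty$,
\[
A-\int_{-\infty}^A(1-\chi)\longrightarrow\int_\R\big(\chi(s)-\one_{\{s<0\}}\big)\,ds=\cE_f+C_d .
\]
The equality follows by shifting $s$ by $d\log|y-y'|$, and $C_d$ is a real number depending only on $d$. The convergence is proved, with
\[
\mu_j(x)=a^{-1}e^{aC_d-aj}\int_{K_0\subset[0,1],\ \gap K_0>e^{-j}}\mathbf E_{K_0}U\;\lambda(dK_0).
\]

It remains to show that $\mu_0>0$. For $j=0$, $h$ is the constant $x$. The variable $H^{-1}W(\{(z,z+1):|z|<1\})$ has variance $2/H$, and has covariance one with every $Z_t$, $t\in[0,1]$. So $\|x\|_K^2\le2|x|^2/H$ for all $K\subset[0,1]$. Also $K_\infty\subset[0,1]$ with positive probability if $K_0=\{t\}\subset(0,1)$. Indeed, with positive probability there is no birth before a given time $s$, and on this event $\sum_le^{-s_l}$ has conditional mean at most $Ce^{-s}$.
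\end{proof}

The next proposition shows that the fine layers average out. It is the only estimate that requires $a<1$.

\begin{proposition}\label{mart}
Let $0<a<1$ and $1<p<\min(2,\frac1a)$. Let $g$ and $F$ be Borel functions with $|g|\le1$ and $|F(z)|\le\Phi(az)/c_N$, and put $M^F=\int g(x)F(\ell_N(x))\,dx$. Then, with constants independent of $g$ and $F$, for all integers $0\le j\le N$,
\[
\|M^F\|_p\le C,\qquad\big\|M^F-\E[M^F|\cF_j]\big\|_p\le Ce^{-cj}.
\]
\end{proposition}

\begin{proof}
Let $M=\int m_N(x)\,dx$. By Proposition \ref{upper}, $\|M\|_p<\infty$. Put $\cG_j=\cF_j$ for $j\le\lfloor N\rfloor$, and let $\cG_{\lfloor N\rfloor+1}$ be generated by all the noise. Within this proof we read $Y^{\lfloor N\rfloor+1}$ as $0$ and $m_{N,\lfloor N\rfloor+1}$ as $m_N$. We claim that for $j\le N$,
\begin{equation}\label{incr}
\big\|\E[M^F|\cG_{j+1}]-\E[M^F|\cG_j]\big\|_p\le Ce^{-cj}\big(1+\|M\|_p\big).
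\end{equation}

\medskip\noindent\textbf{Step 1}\quad We truncate. Fix a small $\eta>0$ and put $r=e^{-(1-\eta)Hj}\ge\eps$. Let
\[
\Omega_1=\Big\{\sup_{[0,1]}|Y^{j+1}|>r\Big\},\qquad\Omega_2=\Big\{\sup_{[0,1]}|Y^j-Y^{j+1}|>2r\Big\}.
\]
Let $\Omega_3\in\cG_j$ be the event that $|X^j_t-X^j_{t'}|>r$ for some $t,t'\in[0,1]$ with $|t-t'|\le e^{-j}$. By Lemma \ref{reg}, each of these events has probability at most $C\exp(-ce^{2\eta Hj})$. Define
\[
\ell^*(x)=\int_0^1f_N(Z_t-x)\one_{\{|Y^j_t|\le3r\}}\,dt,\qquad M^*=\one_{\Omega_3^c}\int g(x)F(\ell^*(x))\,dx .
\]
Since $\ell^*\le\ell_N$, we have $|M^F-M^*|\le2M\one_{\Omega_1\cup\Omega_2\cup\Omega_3}$. The event $\Omega_1$ is independent of $\cG_{j+1}$, while $\Omega_2,\Omega_3\in\cG_{j+1}$. H\"older's inequality, used conditionally for $\Omega_1$, gives
\[
\big\|\E[M^F-M^*|\cG_{j+1}]\big\|_p\le2\|M\|_p\,\P(\Omega_1)^{1-\frac1p}+2\big\|\E[M|\cG_{j+1}]\big\|_{2p}\,\P(\Omega_2\cup\Omega_3)^{\frac1{2p}}.
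\]
By Proposition \ref{upper} and Minkowski's inequality, $\|\E[M|\cG_{j+1}]\|_{2p}\le Ce^{Cj}$. So it suffices to prove (\ref{incr}) with $M^*$ on the left.

\medskip\noindent\textbf{Step 2}\quad Partition $\R^d$ into cubes $Q$ of side $r$, and split $M^*=\sum_QM^*_Q$ accordingly. Given $\cG_j$, the variable $M^*_Q$ depends only on the noise of those intervals of length at most $e^{-j}$ which meet
\[
\{t\in[0,1]:\dist(X^j_t,Q)\le Cr\}.
\]
On $\Omega_3^c$, two cubes at distance at least $C'r$ give time sets at distance greater than $e^{-j}$, and hence disjoint families of intervals. The cubes thus fall into boundedly many classes, within each of which the variables
\[
\Gamma_Q=\E[M^*_Q|\cG_{j+1}]-\E[M^*_Q|\cG_j]
\]
are independent and centered given $\cG_j$.

The von Bahr--Esseen inequality \cite{vBE} states that $\E|\sum\Gamma_i|^p\le2\sum\E|\Gamma_i|^p$ for independent centered real variables and $1\le p\le2$. Applying it conditionally to real and imaginary parts, and then using Jensen's inequality and Proposition \ref{upper}, we get
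\begin{align*}
\E\Big|\sum_Q\Gamma_Q\Big|^p&\le C\sum_Q\E\Big(\int_Qm_{N,j+1}\Big)^p\le Cr^{d(p-1)}\int\E\,m_{N,j+1}(x)^p\,dx\\
&\le C\exp\big(-j\,[(p-1)(1-\eta-ap)-\eta]\big).
\end{align*}
Since $ap<1$, this proves (\ref{incr}) for small $\eta$.

\medskip\noindent\textbf{Step 3}\quad Sum (\ref{incr}) over $j\ge J$ in the case $M^F=M$. For $J\le N$ this gives
\[
\|M\|_p\le Ce^{CJ}+Ce^{-cJ}(1+\|M\|_p).
\]
Choose $J$ so large that $Ce^{-cJ}\le\frac12$. It follows that $\|M\|_p\le C$ for $N\ge J$, and for $N<J$ this is contained in Proposition \ref{upper}. Both assertions now follow.
\end{proof}

\begin{lemma}\label{conc}
For all $a,\delta>0$,
\[
\int\E\big[m_N(x)\one_{\{|\ell_N(x)/N^2-a|>\delta\}}\big]\,dx\le Ce^{-cN}.
\]
\end{lemma}
\begin{proof}
We may assume $\delta<a$. By (\ref{Phi}), $\Phi(az)\le C\Phi(a'z)e^{2(\sqrt a-\sqrt{a'})\sqrt z}$ for $z\ge0$. Take $a'$ slightly above $a$ for the upper deviation and slightly below $a$ for the lower one. By (\ref{first}), the resulting bound is $CN^C$ times
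\[
\exp\big(N(\sqrt{a'}-\sqrt a)(\sqrt{a'}+\sqrt a-2\sqrt{a\pm\delta})\big),
\]
and the exponent is negative.
\end{proof}

We shall also use the probability measure $\Q_N$ on triples $(x,K,W)$, $K\subset[0,1]$, which is proportional to
\[
\frac{a^{|K|}}{(|K|-1)!}\prod_{t\in K}f_N(Z_t-x)\,dx\,dK\,d\P .
\]
Its $(x,W)$-marginal is proportional to $m_N(x)\,dx\,d\P$. Its $(x,K)$-marginal is proportional to $dx\,\nu(dK)$ with $j=0$. By Proposition \ref{limit}, $\int\E m_N(x)\,dx$ has a positive finite limit.

\medskip\noindent\textbf{Proof of Theorem \ref{T1}.}

\medskip\noindent\textbf{Step 1}\quad We prove convergence. Let $g$ be bounded. By Proposition \ref{limit}, $\int g\,m_{N,j}\to ae^{a\cE_f}\int g\,\mu_j$ in $L^1$ for each $j$. By Proposition \ref{mart}, $\int g\,m_N$ is within $Ce^{-cj}$ of $\int g\,m_{N,j}$ in $L^1$, uniformly in $N$. So $\int g\,m_N$ converges in $L^1$, to $ae^{a\cE_f}\lim_j\int g\,\mu_j$. The bound $\E m_N(x)\le Ce^{-c|x|^2}$ prevents mass from escaping. The Riesz representation theorem, applied along a subsequence, now gives a random finite measure $\cM_a$ with
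\begin{equation}\label{conv}
m_N(x)\,dx\Rightarrow a\,e^{a\cE_f}\cM_a .
\end{equation}
It does not depend on $f$, and its total mass has mean $\int\mu_0>0$. The moment bound follows from Proposition \ref{mart}.

Uniformly for $|z/N^2-a|\le\delta$ and large $N$, the ratio $\sqrt N(e^{2\sqrt{az}}-1)/\Phi(az)$ is within $O(\delta)$ of $2\sqrt{\pi/a}$. For all $z\ge1$ it is at most $C\sqrt N$. The set $\{0<\ell_N\le1\}$ has volume at most $C(1+\sup_{[0,1]}|Z|)^d$. Hence (\ref{conv}) and Lemma \ref{conc} give the stated convergence for $\ell_N$. Translating by $-Z_0$ gives it for $L_N$, with a limit that is a function of $B$.

\medskip\noindent\textbf{Step 2}\quad We identify the support. By self-similarity and stationarity of the increments of $B$, the limit (\ref{conv}) exists when $[0,1]$ is replaced by any compact interval $I$ of positive length. Call the resulting measure $\cM^I$. It is carried by $B(I)$, and it increases with $I$ because $\Phi$ is increasing. The probability $p_0=\P(\cM^I\ne0)$ is positive and does not depend on $I$.

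The increments of $B$ are ergodic, so almost surely $\cM^{[i,i+1]}\ne0$ for some integer $i\ge0$. Therefore $p_0=\lim_n\P(\cM^{[0,n]}\ne0)=1$. Using all rational intervals $I\subset[0,1]$, we see that the support of $\cM_a$ is $B([0,1])$.

\medskip\noindent\textbf{Step 3}\quad We prove the claim on multiplicity, working again with $Z$. Under $\Q_N$, list the points of $K$ as $t_1,t_2,\dots$ in order of birth, repeating the last one. The proof of Proposition \ref{limit}, with $j=\theta=0$, is unchanged if $U$ is multiplied by a bounded function of the first $k$ points. So the law of $(t_i)_{i\ge1}$ converges to a law that is absolutely continuous with respect to the birth process started from a uniform point.

By (\ref{conv}), the law of $(x,Z|_{[0,1]})$ converges to the normalization of $\cM_a(dx)\,d\P$. Take a subsequential joint limit. Since $|Z_{t_i}-x|\le C\eps$ under $\Q_N$, in the limit $Z_{t_i}=x$ for all $i$.

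In the birth process every point has infinitely many children almost surely. Otherwise the gap to its right would eventually be constant, so its birth rate would eventually be at least $a/n(s)$. This has infinite integral, contradicting the conditional Borel--Cantelli lemma. Thus the closure of $\{t_i\}$ is a nonempty perfect set on which $Z=x$, and such a set is uncountable. \qed

\section{Proof of Theorem \ref{T2}}

Put $\xi_N(x)=(\ell_N(x)-aN^2)/N$. Under $\Q_N$ this variable fluctuates on the scale $\sqrt N$, while Theorem \ref{T2} concerns the scale one. We therefore need a local limit theorem. In the next two propositions $a>0$ is arbitrary.

\begin{proposition}\label{clt}
For fixed $j$ and $\theta$, in $L^1(dx\otimes\P)$,
\[
\E\big[e^{i\theta\xi_N(x)/\sqrt N}m_N(x)\mid\cF_j\big]\longrightarrow a\,e^{a\cE_f-a\theta^2}\mu_j(x).
\]
\end{proposition}
\begin{proof}
Let $\tilde\xi_N=2(\sqrt{a\ell_N}-aN)$. By Lemma \ref{conc} we may restrict to $|\ell_N/N^2-a|\le\delta_N$, for some $\delta_N\to0$. On this set (\ref{Phi}) gives
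\[
e^{-2i\theta a\sqrt N}\,\Phi\big(ae^{2i\theta/\sqrt N}\ell_N\big)=\Phi(a\ell_N)\exp\big(i\theta\tilde\xi_N/\sqrt N-a\theta^2+o(1)\big).
\]
Proposition \ref{limit}, with $2\theta$ in place of $\theta$, yields the claim for $\tilde\xi_N$. Taking $j=0$ shows that $\tilde\xi_N/\sqrt N$ is tight under $\Q_N$. Since $\xi_N=\tilde\xi_N(1+o(1))$ on the same set, the claim follows for $\xi_N$.
\end{proof}

\begin{proposition}\label{smooth}
For every $\Theta>0$ there are $c,C$ such that, for $|\theta|\le\Theta$ and $j\le N/2$,
\[
\int\E\,\Big|\E\big[e^{i\theta\xi_N(x)}m_N(x)\mid\cF_j\big]\Big|\,dx\le C\big(e^{-cN\theta^2}+N^{-1}\big).
\]
\end{proposition}

\begin{proof}
Let $\delta\in(0,\frac12)$ be small, in a way to be specified, and put $J=(1-\delta)N$ and $r=e^{-J}$. We may assume that $N$ is large. It suffices to find a $\sigma$-field $\cH\supset\sigma(x,\cF_J)$ such that
\begin{equation}\label{goal}
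\big|\E_{\Q_N}[e^{i\theta\xi_N(x)}\mid\cH]\big|\le e^{-cN\theta^2}
\end{equation}
outside an event of $\Q_N$-probability $O(1/N)$.

\medskip\noindent\textbf{Step 1}\quad Call $t\in K$ \emph{isolated} if $(t-4r,t+4r)$ lies in $[0,1]$ and contains no other point of $K$. We show that there are many isolated points. By (\ref{expand}) and (\ref{first}) with parameter $3a/4$,
\[
\Q_N(|K|\le3aN/4)\le C(4/3)^{3aN/4}e^{-aN/4}\le Ce^{-cN}.
\]
Let $k(K)$ be as in Lemma \ref{small}, with $j=0$ and $u_0=4r$. That lemma gives $\E_{\Q_N}2^{k(K)}\le Ce^{C\delta N}$. So for small $\delta$, $k(K)\le aN/10$ except with probability $Ce^{-cN}$. At most $2k(K)$ gaps are shorter than $4r$, so at most $4k(K)+2$ points fail to be isolated. Hence there are at least $aN/4$ isolated points, except with probability $Ce^{-cN}$.

The bounds of Lemma \ref{reg} at level $J$, with $z=N^2$, fail with $\P$-probability at most $Ce^{-cN^4}$. By the Cauchy--Schwarz inequality and Proposition \ref{upper}, they fail with $\Q_N$-probability at most $Ce^{-N}$.

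Let $\cH_0=\sigma(x,K,\cF_J,Y^J|_K)$. From now on we work on the $\cH_0$-measurable event that there are at least $aN/4$ isolated points, that the bound on $X^J$ holds, and that $|Y^J_t|\le N^2r^H$ for $t\in K$.

\medskip\noindent\textbf{Step 2}\quad We split off independent terms. The density of $\Q_N$ is $\cH_0$-measurable. So given $\cH_0$, the noise on lengths at most $r$ is a white noise conditioned on $Y^J|_K$.

For isolated $t$, let $\cN_t$ be the family of intervals of length at most $r$ contained in $(t-2r,t+2r)$. These families are disjoint. The noise on $\cN_t$ determines $Y^J$ on $[t-r,t+r]$, and it affects $Z$ only in $(t-2r,t+2r)$. Let $\cH$ be generated by $\cH_0$ and the noise outside $\bigcup_t\cN_t$. Given $\cH$, the noises on the families $\cN_t$ are independent, and each is conditioned only on its own value $Y^J_t$. Define
\[
U_t=\frac1{\delta N}\int_{|t'-t|\le r}f_N(Z_{t'}-x)\,dt',\qquad U'_t=\frac1{\delta N}\int_{r<|t'-t|<2r}f_N(Z_{t'}-x)\,dt' .
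\]
Then $\xi_N(x)$ is an $\cH$-measurable variable plus $\delta\sum_t(U_t+U'_t)$. The terms of this sum are independent given $\cH$.

\medskip\noindent\textbf{Step 3}\quad We estimate the moments of $U_t$ given $\cH$. They are computed for $Y^J$ conditioned on $Y^J_t$ alone, with $X^J$ fixed, and all error terms below are uniform. By (\ref{one}) and Lemma \ref{lnd}(ii), the mean of $\delta NU_t$ is at most
\[
C+2\int_{e^{-N}}^r\big(1+C(u/r)^H\big)\frac{du}u\le2\delta N+C .
\]
Applying (\ref{one}) and Lemma \ref{lnd}(i) four times bounds the fourth moment of $U_t$ by a constant independent of $\delta$.

For the second moment, consider $u_1,u_2$ with
\[
u_1\le e^{-\sqrt N}r,\qquad e^{-N+\sqrt N}\le u_2\le e^{-\sqrt N}u_1 .
\]
There are six disjoint families of pairs $\{t_1,t_2\}$: four of the form $\{t\pm u_1,\,t\pm u_2\}$, with independent signs, and two of the form $t_1=t\pm u_1$, $t_2=t_1+u_2$. By Lemmas \ref{lnd}(i) and \ref{norm}, the conditional mean of $f_N(Z_{t_1}-x)f_N(Z_{t_2}-x)$ is at least
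\[
(u_1u_2)^{-1}\,\mathbf E_y\,e^{-\frac12|\zeta_1|^2-\frac12|\zeta_2|^2}.
\]
Here $\zeta_1,\zeta_2$ are the innovations at $t_1,t_2$ of $\varphi=x+\eps y-X^J$. The mark $y_t$ is the one determined by $\varphi(t)=Y^J_t$, and it lies in the support of $f$.

We have $\|\varphi\|_{\{t\}}\le CN^2$. In (\ref{innov}), $|\Delta|\le C\eps u_i^{-H}+N^2(u_i/r)^{2/5-H}=o(1)$, because $H<\frac25$. Moreover $1-vu_i^{-2H}\le Ce^{-H\sqrt N}$ by Lemma \ref{lnd}(ii). Hence $\zeta_1,\zeta_2=o(1)$. The region for $(u_1,u_2)$ has measure $\frac12(\delta N-3\sqrt N)^2$ under $du_1du_2/(u_1u_2)$, and each pair can be ordered in two ways. So the second moment of $U_t$ is at least $6-o(1)$.

Let $\widetilde U_t$ be a conditionally independent copy of $U_t$. For large $N$, the difference $U_t-\widetilde U_t$ has second moment at least $3$ and bounded fourth moment. There are therefore constants $c_1,C_1$, independent of $\delta$, such that
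\[
\Q_N\big(1\le|U_t-\widetilde U_t|\le C_1\mid\cH\big)\ge c_1 .
\]

\medskip\noindent\textbf{Step 4}\quad The times in the integral $U'_t$ are at distance at least $r$ from $K$. By (\ref{one}) and Lemma \ref{lnd}(i), $\E_{\Q_N}[U'_t|\cH_0]\le C/(\delta N)$. Call $t$ \emph{good} if $\Q_N(U'_t>\frac14\mid\cH)\le c_1/4$. By Markov's inequality, each isolated point fails to be good with probability $O(1/N)$ given $\cH_0$. A second application shows that at least half of them are good, except with probability $O(1/N)$.

For good $t$, two conditionally independent copies of $U_t+U_t'$ differ by an amount in $[\frac12,C_1+\frac12]$ with probability at least $c_1/2$. Choose $\delta$ so small that also $\delta\Theta(C_1+1)\le1$. The squared modulus of a characteristic function is the mean cosine of such a difference, so
\[
\big|\E_{\Q_N}[e^{i\theta\delta(U_t+U'_t)}\mid\cH]\big|^2\le1-c\delta^2\theta^2\qquad(|\theta|\le\Theta).
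\]
Multiplying over at least $aN/8$ good points gives (\ref{goal}).
\end{proof}

\noindent\textbf{Proof of Theorem \ref{T2}.}
Let $0<a<1$, and let $g\ge0$ be bounded and continuous. Put
\[
S_N(\theta)=\int g(x)e^{i\theta\xi_N(x)/\sqrt N}m_N(x)\,dx,\qquad S=a\,e^{a\cE_f}\cM_a(g).
\]
By Propositions \ref{mart} and \ref{clt}, $S_N(\theta)\to e^{-a\theta^2}S$ in $L^1$ for each $\theta$. By Propositions \ref{mart} and \ref{smooth}, with $j=\lfloor N/2\rfloor$,
\[
\E|S_N(\theta)|\le C\big(e^{-c\theta^2}+N^{-1}\big)\qquad\text{for }|\theta|\le\Theta\sqrt N .
\]
Let $G$ be continuous and integrable, with Fourier transform $\widehat G$ supported in $[-\Theta,\Theta]$. Fourier inversion and dominated convergence give, in $L^1$,
\begin{equation}\label{llt}
\sqrt N\int g\,G(\xi_N)\,m_N\,dx=\frac1{2\pi}\int\widehat G\Big(\frac\theta{\sqrt N}\Big)S_N(\theta)\,d\theta\longrightarrow\frac{S}{\sqrt{4\pi a}}\int G .
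\end{equation}

One such function is $\xi^{-2}\sin^2\xi+(\xi-1)^{-2}\sin^2(\xi-1)$, which is at least $c/(1+\xi^2)$. So the $L^1$ norm of the left side of (\ref{llt}) is at most $C\sup_\xi(1+\xi^2)|G(\xi)|$ for every Borel $G$. Convolution with Fej\'er kernels approximates in this norm any continuous $G$ that is $o(\xi^{-2})$ at infinity. Hence the convergence in (\ref{llt}) holds for all such $G$. By squeezing between continuous functions, it also holds for
\[
G(\xi)=2\sqrt{\pi/a}\;e^{-\xi}\,\one_{\{\xi\ge b\}}.
\]

Now write
\[
N^{1-a\kappa}e^{aN}\one_{\{\xi_N\ge b\}}=\sqrt N\,G_N(\xi_N)\,m_N,\qquad G_N(\xi)=\frac{\sqrt N\,e^{2aN}\one_{\{\xi\ge b\}}}{\Phi(a^2N^2+aN\xi)}.
\]
By (\ref{Phi}), $G_N\to G$ locally uniformly, and $G_N(\xi)\le Ce^{-c\sqrt{|\xi|}}$ for large $N$. So $\sup_\xi(1+\xi^2)|G_N-G|\to0$, and we may replace $G$ by $G_N$ on the left of (\ref{llt}). The limit is
\[
\frac{2\sqrt{\pi/a}\;e^{-b}}{\sqrt{4\pi a}}\;a\,e^{a\cE_f}\cM_a(g)=e^{a\cE_f-b}\cM_a(g).
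\]
This proves the first assertion.

For (\ref{tail}), let $a>0$ be arbitrary, take $g=1$, and repeat the argument with $\E S_N(\theta)$ in place of $S_N(\theta)$. Only Propositions \ref{clt} and \ref{smooth} with $j=0$ are needed. We obtain (\ref{tail}) with $C_{a,d}=\int\mu_0(x)\,dx$. \qed

\end{document}
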